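# Exact Monte Carlo: perfect simulation of continuum fields in infinite volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an exact sampler for weakly coupled polynomial Euclidean field theories on the whole of $\mathbb R^d$. These include $P(\phi)_2$, $\Phi^4_3$, and the fractional $\Phi^4$ models in dimension at most four throughout their subcritical range. Such a field is defined by removing a frequency cutoff and a volume cutoff, and Markov chain simulation adds a third approximation through burn-in. Our algorithm has none of the three biases. It reveals a single sample on any window, at any resolution and to any guaranteed accuracy. The expected cost is linear in the volume of the window and almost linear in the number of values returned. We deduce exact sampling of posteriors with these priors, and unbiased estimators of all smeared correlation functions with finite variance and finite expected computing time. The main tool is a truncated effective potential which satisfies Polchinski's equation as an inequality, up to a summable error, however large the field is. It generates a transport map that turns the target into a dilute gas of defects, to which coupling from the past applies.

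## 1. Introduction

Many distributions of interest in Monte Carlo are defined only as limits. Agapiou, Roberts and Vollmer [1] asked how far one can avoid the bias that comes from stopping short of the limit. For targets with a log-Lipschitz density with respect to a sufficiently regular Gaussian measure, they removed the biases of discretisation and burn-in together. They obtained unbiased estimators, and regarded direct simulation of such targets as generally infeasible.

A severe test of this programme is a Euclidean field, written formally as
$$
\nu(d\phi)\propto\exp\Big(-\int_{\mathbb R^d}\Big[\tfrac12\phi\,(1-\Delta)^s\phi+\lambda P(\phi)\Big]dx\Big)\,d\phi .
$$
In the main examples its samples are distributions, and the polynomial $P$ needs divergent corrections. The $\Phi^4_3$ measure is singular with respect to its Gaussian reference even in finite volume [3]. Standard simulation makes three approximations:

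- it discards the high frequencies;
- it replaces $\mathbb R^d$ by a torus;
- it stops a Markov chain after finitely many steps.

We show that, for small $\lambda>0$, all three can be removed at almost the cost of writing down the output. We obtain:

- an exact sampler for the continuum, infinite-volume field (Theorem 2.4);
- exact posterior sampling and unbiased estimation at the canonical Monte Carlo rate (Theorem 2.5).

### 1.1. Overview of existing results

Debiasing by a random truncation level was developed by Rhee and Glynn [24]. Couplings that apply it to Markov chains and discretised models appear in [1, 14, 15]. The method needs the approximation error to fall quickly relative to the cost. For Gaussian references with eigenvalues $\ell^{-2a}$, the results of [1] on the preconditioned Crank–Nicolson algorithm require at least $a>3/2$. For $\Phi^4_3$ on a torus, $a=1/3$.

Coupling from the past [23] has been extended to infinite volume for lattice systems and point processes [2, 11, 12]. These methods assume that local conditional probabilities or rates can be evaluated. In a renormalised field, every unit cube holds infinitely many interacting variables and the local energy diverges. Simulation of diffusion paths with guaranteed error bounds is studied in [5, 6]. To our knowledge, neither an exact sampler nor an unbiased estimator with finite variance and finite expected cost was known for our fields in infinite volume with $d\ge2$.

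The weakly coupled $P(\phi)_2$ and $\Phi^4_3$ measures were constructed in [13] and [10, 20]. Ergodicity of the infinite-volume $\Phi^4_3$ dynamics is recent [9, 26]. For fractional $\Phi^4$ models, subsequential limits are constructed in the whole subcritical range in [8], and a mass gap is proved in the planar Wick-ordering range in [7]. We use none of these results. Convergence of the cutoff measures will follow from the algorithm.

Several of our ingredients come from earlier work.

- The perturbative estimates follow Polchinski [22] and Keller, Kopper and Salmhofer [16].
- The transport is the heat-flow map of Kim and Milman [17], which Shenfeld [25] connected to renormalisation. Lüscher [19] proposed perturbative trivialising maps for lattice simulation.
- Reweighting an approximate renormalisation flow by its residual is used in [3, 21]. Meyer [21] identifies large fields and infinite volume as the obstacles to that approach for the sine-Gordon model.
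- Using the leading power of the interaction to control large fields is classical [4].
- The backwards recursion combines the clan of ancestors of [11] with random interaction ranges as in [12]. Exceptionally large Gaussian coefficients are singled out as in [6].

The new steps are the truncation that gives the inequality of Lemma 6.1, and the reduction of the resulting measure to a gas of defects that can be sampled locally.

### 1.2. Notation

We use the maximum norm for positions and the Euclidean norm for frequencies. Plane waves are $e^{2\pi ik\cdot x}$. Objects on $\mathbb T_L=(\mathbb R/L\mathbb Z)^d$ are identified with periodic objects on $\mathbb R^d$, and $\|\cdot\|_1$ is taken over one period.

A *site* is a point of $\mathbb Z^d$ or of $(\mathbb Z/L\mathbb Z)^d$. We put $Q_x=x+[0,1)^d$. The ball $B(x,R)$ consists of the sites at distance strictly less than $R$ from $x$, so $B(x,0)=\emptyset$. We also put $\mathbb L_j=2^{-j-2}\mathbb Z^d$.

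Constants $c,C>0$ may depend on $d,s,P$ and on any fixed exponents or orders of differentiation. They never depend on the cutoffs or the scale. They depend on $\lambda$ only in cost estimates and in section 6.3.

### 1.3. Organisation of the paper

Section 2 states the main results. Section 3 constructs the transport map, and section 4 the backwards recursion. Section 5 discusses limitations. The proofs are in section 6, apart from the numerical analysis, which is in section 7.

## 2. Exact simulation of polynomial fields in infinite volume

### 2.1. Setup

**Assumption 2.1.** The polynomial $P(u)=\sum_mP_mu^m$ is even and monic, of degree $q\ge4$, and
$$
d\le\frac{2q}{q-2},\qquad \kappa_0:=\max\Big(0,\frac d2-s\Big)<\frac dq .
$$

The second condition is subcriticality. For $q=4$ the assumption reads $d\le4$ and $s>d/4$.

Let $\beta$ be the smooth increasing function that equals $0$ on $(-\infty,1]$, equals $1$ on $[2,\infty)$, and in between is
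$$
\beta(u)=\Big(1+\exp\Big(\frac1{u-1}-\frac1{2-u}\Big)\Big)^{-1}.
$$
Put $\vartheta(k)=\cos^2(\pi\beta(|k|)/2)$, and let $K_t$ be the Fourier multiplier $\vartheta(2^{-t}k)$. It preserves frequencies $|k|\le2^t$ and removes frequencies $|k|\ge2^{t+1}$.

For integers $L,T\ge1$, let $\mu_{L,T}$ be the centred Gaussian measure on $\mathbb T_L$ with covariance $K_{T-1}(1-\Delta)^{-s}$, and set
$$
\nu_{L,T}(d\phi)\propto\exp\Big(-\int_{\mathbb T_L}P_{L,T}(\phi(x))\,dx\Big)\mu_{L,T}(d\phi).\tag{2.1}
$$

The polynomial $P_{L,T}$ is given by the usual zero-momentum renormalisation. Consider pairs $(n,m)$ with $n\ge1$, $m$ even and $2\le m\le(q-2)n+2$. Call such a pair *relevant* if
$$
d(1-n)+(qn-m)\kappa_0\ge0.
$$
There are finitely many relevant pairs, and $P_{L,T}(u)$ is a linear combination of the corresponding monomials $\lambda^nu^m$. Its coefficients are fixed recursively by requiring that the formal series
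$$
-L^{-d}\log\int\exp\Big(-\int_{\mathbb T_L}P_{L,T}(u+\phi)\Big)\mu_{L,T}(d\phi)\tag{2.2}
$$
has the same coefficient of $\lambda^nu^m$ as $\lambda P(u)$, for each relevant pair.

**Example 2.2.** For $d=2$ and $s=1$ this is Wick ordering, and gives $P(\phi)_2$. For $d=3$, $s=1$ and $P(u)=u^4$, it gives the standard $\Phi^4_3$ interaction
$$
P_{L,T}(u)=\lambda u^4-6\lambda\,\mathcal C(0)\,u^2+48\lambda^2\Big(\int_{\mathbb T_L}\mathcal C^3\Big)u^2,
$$
where $\mathcal C$ is the covariance function of $\mu_{L,T}$.

**Assumption 2.3.** The following operations have unit cost: real arithmetic, comparison, rounding, memory access, drawing a uniform variable, and evaluating elementary functions, the normal distribution function or its inverse. An algorithm may contain finitely many constants that depend on the model.

### 2.2. Main results

The function $K_j\phi$ is the field at resolution $2^{-j}$, and $\mathbb L_j$ is its Nyquist lattice.

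**Theorem 2.4.** *Under Assumptions 2.1 and 2.3 there is $\lambda_0>0$ such that the following hold for $0<\lambda\le\lambda_0$.*

1. *As $L,T\to\infty$ in any manner, the finite-dimensional distributions of $\nu_{L,T}$ converge to those of a probability measure $\nu$ on $\mathcal S'(\mathbb R^d)$.*

2. *For every $\theta>0$ there is an algorithm whose random input defines a sample $\phi$ with law exactly $\nu$. Given a finite set $\Lambda\subset\mathbb Z^d$, an integer $j\ge0$ and $\delta\in(0,1)$, it returns numbers $\hat\phi(x)$ such that, almost surely,*
$$
|\hat\phi(x)-K_j\phi(x)|\le\delta\qquad\text{for all }x\in\mathbb L_j\cap\bigcup_{z\in\Lambda}Q_z .
$$
*Successive requests refer to the same $\phi$. The expected computing time of a request is at most*
$$
C\,|\Lambda|\,2^{dj}\,(2^j/\delta)^\theta .\tag{2.3}
$$

A request returns $4^d|\Lambda|2^{dj}$ numbers, so (2.3) is optimal up to its last factor. The parameter $\delta$ only specifies how many digits of an exact sample are displayed. In particular, exact decisions about the sample can be made in finite expected time, as the next result illustrates.

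Let $\mathcal L:\mathbb R^k\to(0,1]$ be a Lipschitz likelihood and let $x_1,\dots,x_k\in\mathbb L_{j_0}$. Define the posterior
$$
\nu^{\mathcal L}(d\phi)\propto\mathcal L\big(K_{j_0}\phi(x_1),\dots,K_{j_0}\phi(x_k)\big)\,\nu(d\phi).
$$
This covers blurred observations with Gaussian noise, and $\mathcal L=1$ gives $\nu$. Let $\psi_1,\dots,\psi_l$ be Schwartz functions, and let $F:\mathbb R^l\to\mathbb R$ satisfy
$$
|F(u)-F(v)|\le C|u-v|^\alpha(1+|u|+|v|)^C
$$
for some $\alpha\in(0,1]$. We assume that $\mathcal L$, $F$ and the $\psi_i$ can be evaluated at unit cost.

**Theorem 2.5.** *For $0<\lambda\le\lambda_0$, part 2 of Theorem 2.4 also holds for $\nu^{\mathcal L}$, with a constant depending on the likelihood. Moreover,*
$$
\mathbb E_{\nu^{\mathcal L}}\,F\big(\phi(\psi_1),\dots,\phi(\psi_l)\big)
$$
*has an unbiased estimator with finite variance and finite expected computing time.*

Averaging independent copies gives root mean square error $\epsilon$ at expected cost $O(\epsilon^{-2})$.

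**Remark 2.6.** These theorems use the polynomial and local form of the interaction. They do not contain the results of [1], whose potentials need not have this form.

## 3. Removing the frequency cutoff, using a transport map

From now on, either $L$ and $T$ are both finite or $L=T=\infty$. Functionals involving an integral over all of space are used only in the finite case. Their kernels make sense in both.

### 3.1. Setup

Choose $\kappa\in(\kappa_0,d/q)$ and put $\eta=d/q-\kappa$. We take $\kappa$ so close to $\kappa_0$ that
$$
\sigma_{n,m}:=d(1-n)+(qn-m)\kappa=d-m\kappa-nq\eta
$$
is negative for every pair that is not relevant. It is positive for every relevant pair except $(1,q)$. Assumption 2.1 gives
$$
\sigma_{n,m}\le\sigma_{2,2}<d(q-2)/q\le2\qquad(n\ge2).\tag{3.1}
$$
Fix an integer $N\ge2d/\eta$. All relevant pairs have $n\le N$, and all except $(1,q)$ have $m<q$. Define
$$
\rho_t=(2^{dt}/\lambda)^{1/q},\qquad \varepsilon_t=2^{\kappa t}/\rho_t=\lambda^{1/q}2^{-\eta t}.
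$$
At scale $t$ the field is typically at most of order $2^{\kappa t}$. We shall regard it as large when it exceeds $\rho_t$.

**Gaussian coordinates.** Decompose $(1+4\pi^2|k|^2)^{-s}=\sum_{j\ge0}c_j(k)$ using the factors $\vartheta(k)$ for $j=0$ and $\vartheta(2^{-j}k)-\vartheta(2^{1-j}k)$ for $j\ge1$. These factors have smooth square roots. Let $C_j$ and $e_j$ be the inverse Fourier transforms of $c_j$ and $2^{-(j+2)d/2}\sqrt{c_j}$. Poisson summation and integration by parts give, for every $A$,
$$
\sum_{b\in\mathbb L_j}e_j(x-b)e_j(x'-b)=C_j(x-x'),\qquad |e_j(x)|\le C2^{\kappa j}(1+2^j|x|)^{-A}.\tag{3.2}
$$
Write $\xi_j=\sum_b\zeta_{j,b}\,e_j(\cdot-b)$. If the $\zeta_{j,b}$ are independent standard normal variables on the torus, then $\sum_{j<T}\xi_j$ has law $\mu_{L,T}$.

Group the coordinates by unit cubes:
$$
\zeta_x=(\zeta_{j,b}:j\ge0,\ b\in\mathbb L_j\cap Q_x),\qquad \|\zeta_x\|=\sup_{j,b}\varepsilon_j^{1/2}|\zeta_{j,b}|.
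$$
Let $\gamma$ be the standard Gaussian law of $\zeta_x$. The *type* $r(\zeta_x)$ is the least integer $r\ge0$ with $\|\zeta_x\|\le(r+1)^d$. We consider only configurations whose types are all finite.

**Effective potentials.** For $t\in(j,j+1)$, Polchinski's operator is
$$
\mathcal H[U]=\partial_tU+\tfrac12\mathbb E\,D^2U[\xi_j,\xi_j]-\tfrac12\langle\nabla U,C_j*\nabla U\rangle .
$$
We solve $\mathcal H[V]=0$ to order $N$ in $\lambda$, ignoring terms that do not depend on $\phi$. For $\phi=\sum_k\phi_ke^{2\pi ik\cdot x}$, write
$$
V_t=\sum_{n\le N}\sum_m\lambda^nV^{n,m}_t,\qquad V^{n,m}_t(\phi)=L^d\sum_{k_1+\dots+k_m=0}v^{n,m}_t(k)\prod_i\phi_{k_i}.
$$
The symbols $v^{n,m}_t$ are symmetric functions on
$$
\Omega_t=\Big\{k:\ \sum_ik_i=0,\ \max_i|k_i|\le2^{t+4}\Big\}.
$$
The equation becomes $\partial_tv^{n,m}_t=w^{n,m}_t$, where
$$
\begin{aligned}
w^{n,m}_t(k)={}&-\binom{m+2}{2}L^{-d}\sum_{k'\in L^{-1}\mathbb Z^d}c_j(k')\,v^{n,m+2}_t(k,k',-k')\\
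&+\frac12\sum m_1m_2\,\mathrm{Sym}\Big[v_t^{n_1,m_1}(k_1,\dots,k_{m_1-1},-\bar k)\,c_j(\bar k)\,v_t^{n_2,m_2}(\bar k,k_{m_1},\dots,k_m)\Big].
\end{aligned}\tag{3.3}
$$
The second sum is over $n_1+n_2=n$ and $m_1+m_2=m+2$. Here $\bar k=k_1+\dots+k_{m_1-1}$, and Sym averages over permutations of $k$. Symbols outside the range of pairs in section 2.1 are zero. For $L=\infty$ the normalised sum over $k'$ is an integral.

We take the solution
$$
v^{n,m}_t(k)=
\begin{cases}
P_m1_{\{n=1\}}+\displaystyle\int_0^tw^{n,m}_u(0)\,du-\int_t^T\big(w^{n,m}_u(k)-w^{n,m}_u(0)\big)du,&(n,m)\text{ relevant},\\[2mm]
-\displaystyle\int_t^Tw^{n,m}_u(k)\,du,&\text{otherwise}.
\end{cases}\tag{3.4}
$$

**Lemma 3.1.** *The symbols are well defined, real and even. On $\Omega_t$, for every $\ell\ge0$,*
$$
|\nabla_k^\ell v^{n,m}_t|+|\nabla_k^\ell w^{n,m}_t|\le C2^{(\sigma_{n,m}-\ell)t}.
$$
*As $L,T\to\infty$ they converge on $\Omega_t$, with all derivatives, to the symbols for $L=T=\infty$. For finite cutoffs, $V_T(\phi)=\int P_{L,T}(\phi)$.*

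### 3.2. The truncated flow

The polynomial $V_t$ is a poor approximation for large fields. We truncate it using
$$
f(u)=(1-\beta(|u|))u^q+\beta(|u|)|u|,\qquad \chi(u)=u\,(1-\beta(|u|/2)).
$$
With $y=\phi/\rho_t$ and $\tilde V_t=V_t-\lambda\int\phi^q$, set
$$
U_t(\phi)=2^{dt}\int_{\mathbb T_L}f(y)\,dx+\tilde V_t\big(\rho_tK_{t+2}\chi(y)\big).\tag{3.5}
$$
The $t$-derivative of the first term is $2^{dt}\int g(y)$, where
$$
g(u)=\frac{d\log2}{q}\big(qf(u)-uf'(u)\big)\ \ge\ c\,\beta(|u|)\,|u| .\tag{3.6}
$$
Indeed, $qf-uf'=(q-1)\beta u+u\beta'(u^q-u)$ for $u\ge0$. Thus raising the threshold $\rho_t$ produces a positive term exactly where the field is large. This term will absorb the errors caused by the truncation.

For $t\in(j,j+1)$, a *local term of order $a$* is an expression
$$
p_1(y(x))\int\Psi(z_2,\dots,z_m)\prod_{i=2}^mp_i\big(y(x+2^{-j}z_i)\big)\,dz ,
$$
where each $p_i$ is one of $\chi,\chi',\chi'',u\chi',f',f''$, and each Schwartz seminorm of $\Psi$ is $O(\varepsilon_j^a)$. For $m=1$ the kernel $\Psi$ is a number.

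Each $p_i$ is bounded with bounded derivatives, and agrees on $[-1,1]$ with a polynomial $p_i^\circ$. A superscript $\circ$ on a sum of local terms means that every $p_i$ is replaced by $p_i^\circ$.

**Lemma 3.2.** *There are finite sums $G_t$ and $\Pi_t$ of local terms of order $2$, and a finite sum $\Xi_t$ of local terms of order $2N$ built from $\chi$ alone, such that for finite cutoffs*
$$
\nabla U_t(\phi)(x)=2^{dt}\rho_t^{-1}\big[f'(y(x))+G_t(x;y)\big],\qquad
\mathcal H[U]_t(\phi)=2^{dt}\int\big[g(y(x))+\Pi_t(x;y)\big]dx .\tag{3.7}
$$
*The integral $\int(\Pi_t^\circ-\Xi_t^\circ)(x;y)\,dx$ takes the same value for all $y$ with frequencies in $|k|\le2^{j+2}$. All kernels converge in $L^1$ as $L,T\to\infty$.*

The limiting kernels define $\nabla U_t$, $\Pi_t$ and $\Xi_t$ for $L=T=\infty$. Define the residual density
$$
\mathfrak h_t(x;\phi)=2^{dt}\big[g(y(x))+\Pi_t(x;y)-\Pi^\circ_t(x;y)+\Xi^\circ_t(x;y)\big].
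$$
If $\phi$ has frequencies in $|k|\le2^{j+1}$, its integral over the torus is $\mathcal H[U]_t(\phi)$ up to a constant. Also
$$
\|y\|_\infty\le1\quad\Longrightarrow\quad|\mathfrak h_t|\le C2^{dj}\varepsilon_j^{2N}.\tag{3.8}
$$
For finite $T$ we need the density of $V_T-U_T$ as well. With $\tilde P(u)=P_{L,T}(u)-\lambda u^q$, it is
$$
\mathfrak h^{\rm end}(x;\phi)=2^{dT}\big(y^q-f(y)\big)+\tilde P(\rho_Ty)-\tilde P\big(\rho_TK_{T+2}\chi(y)\big).
$$
It vanishes when $\|y\|_\infty\le1$ and $\phi$ has frequencies in $|k|\le2^T$.

The transport map $\zeta\mapsto\phi_t(\zeta)$ starts from $\phi_0=0$. For $t=j+u^2$ with $u\in[0,1]$, it is defined by
$$
\begin{gathered}
\phi_t=\phi_j+u\sum_{b\in\mathbb L_j}X_{j,b}(u)\,e_j(\cdot-b),\\
\frac{dX_{j,b}}{du}=-\int_{\mathbb R^d}e_j(x-b)\,\nabla U_t(\phi_t)(x)\,dx,\qquad X_{j,b}(0)=\zeta_{j,b}.
\end{gathered}\tag{3.9}
$$
If $\|\zeta_x\|$ grows at most polynomially in $x$, this is an equation for $X_j-\zeta_j\in\ell^\infty$ with a bounded Lipschitz vector field. It therefore has a unique solution.

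When $\sup_x\|\zeta_x\|<\infty$, define the energy of a site by
$$
h_x(\zeta)=\int_{Q_x}\Big[\int_0^T\mathfrak h_t(x';\phi_t)\,dt+\mathfrak h^{\rm end}(x';\phi_T)\Big]dx',
$$
omitting the last term if $T=\infty$. Note that $h_x(0)=0$. On the torus put $\mathcal E=\sum_xh_x$. Let $\zeta^B$ equal $\zeta$ on $B$ and zero elsewhere, and for integers $R\ge1$ put
$$
D_{x,R}(\zeta)=h_x\big(\zeta^{B(x,R)}\big)-h_x\big(\zeta^{B(x,R-1)}\big).
$$

**Proposition 3.3.** *For sufficiently small $\lambda$ the following hold.*

1. *For finite cutoffs, if $\zeta$ has law proportional to $e^{-\mathcal E(\zeta)}\prod_x\gamma(d\zeta_x)$, then $\phi_T(\zeta)$ has law $\nu_{L,T}$.*
2. *For finite cutoffs, $\mathcal E(\zeta)\ge-C\sum_x\|\zeta_x\|$.*
3. *If $r(\zeta_z)<R$ for all $z\in B(x,R)$, then $|D_{x,R}(\zeta)|\le C\varepsilon_0^NR^{-8d}$.*
4. *Fix a finitely supported $\zeta$ and regard it as a configuration on large tori. As $L,T\to\infty$, the quantities $h_x(\zeta)$ and $\phi_t(\zeta)$ converge to their values for $L=T=\infty$. The fields converge boundedly and locally uniformly.*

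**Proposition 3.4.** *Let $L=T=\infty$. Let $\zeta$ be finitely supported, with coordinates available at unit cost and with $\sup_x\|\zeta_x\|\le Z$ for a given $Z\ge1$. Let $\theta>0$ and $\delta\in(0,1)$.*

1. *The values of $K_j\phi_{j+2}(\zeta)$ on $\mathbb L_j\cap Q_x$ can be computed to accuracy $\delta$ at cost $CZ^C2^{dj}(2^j/\delta)^\theta$.*
2. *The number $h_x(\zeta)$ can be computed to accuracy $\delta$ at cost $CZ^C\delta^{-1/2}$.*

## 4. Removing the volume cutoff and the burn-in, using coupling from the past

### 4.1. Setup

Let $\pi_R=R^{-6d}-(R+1)^{-6d}$, a probability distribution on the integers $R\ge1$. We use a small constant $a>0$ and a large constant $M$, both depending only on $d$. They are chosen in section 6.2, before $\lambda_0$.

Put $a_R=a\pi_R/|B(0,R)|$. Then
$$
a_R\ge cR^{-8d},\qquad\sum_{(x,R):\,z\in B(x,R)}a_R=a\quad\text{for every site }z.\tag{4.1}
$$
Let $J_{x,R}$ be $D_{x,R}$ clipped to $[-a_R,a_R]$. On the torus put $J=\sum_{x,R}J_{x,R}$. This is a uniformly weak interaction of infinite range.

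The rest of the energy is confined to defects. A *polymer* is a pair $(S,\tau)$, where $S$ is a finite, nonempty, nearest-neighbour connected set of sites and $\tau=(\tau_z)_{z\in S}$ is a configuration such that
$$
S=\bigcup_{z\in S}B\big(z,2r(\tau_z)\big).
$$
Its energy is
$$
\mathcal E_S(\tau)=\sum_{(x,R):\,B(x,R)\subset S}(D_{x,R}-J_{x,R})(\tau).
$$

Let $\mathsf p_r$ be the $\gamma$-probability of type $r$, and let $\gamma_r$ be $\gamma$ conditioned on that type. Define
$$
\mathsf{acc}(S,\tau)=\exp\big((M+2a)|S|-\mathcal E_S(\tau)\big)\prod_{z\in S}\frac{2^{r(\tau_z)+1}\,\mathsf p_{r(\tau_z)}}{\mathsf p_0}\tag{4.2}
$$
if $(S,\tau)$ is a polymer, and $\mathsf{acc}(S,\tau)=0$ otherwise.

A *state* consists of a background value $\omega_x$ of type $0$ at every site, together with a family of polymers whose supports are disjoint and non-adjacent. Its *configuration* $\zeta$ equals $\tau$ on the support of each polymer and equals $\omega$ elsewhere.

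### 4.2. Implementation of the backwards recursion

Proposals to change the state arrive as a Poisson process with time axis $\mathbb R$.

- A *refresh* at $z$ arrives at rate $1$. It has support $S=\{z\}$ and proposes a new background value drawn from $\gamma_0$.
- A *birth* on a finite, nonempty, connected set $S$ arrives at rate $e^{-M|S|}$. It proposes independent values $\tau_z\sim\sum_{r\ge0}2^{-r-1}\gamma_r$ and has an exponential lifetime of mean $1$. If accepted, the polymer is removed when its lifetime ends.

A birth proposal, accepted or not, *covers* $(x,t)$ if $x\in S$ and $t$ falls strictly after its arrival and within its lifetime.

Each site $z$ in the support of a proposal carries a Poisson$(4a)$ number of *tests*. A test is a pair $(x,R)$, with $R\sim\pi$ and $x$ uniform in $B(z,R)$. A proposal also carries independent uniform variables for the decisions below.

> **Algorithm 1. Deciding a proposal**
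>
> Let $\zeta$ be the current configuration and $\zeta'$ the configuration that would result from acceptance.
>
> 1. For a birth, reject if $S$ meets or is adjacent to an existing polymer. Otherwise reject with probability $1-\mathsf{acc}(S,\tau)$.
> 2. For each test $(x,R)$, reject with probability
> $$\frac12+\frac{J_{x,R}(\zeta')-J_{x,R}(\zeta)}{4a_R\,n},$$
> where $n=2$ for a refresh and $n=|S\cap B(x,R)|$ for a birth.
> 3. Accept if no rejection has occurred.

Each decision compares a uniform variable with a threshold. We compute the threshold to accuracies $2^{-1},2^{-2},\dots$ until the comparison is certain, so the decision is exact.

The *dependence set* of a proposal is the union of the balls of its tests and, for a birth, of $S$ and its neighbours. A refresh without tests is accepted without inspecting anything.

> **Algorithm 2. $\mathsf{State}(x,t)$, the state at $x$ just before time $t$**
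>
> 1. Find the last refresh proposal at $x$ before $t$, and all birth proposals covering $(x,t)$.
> 2. For each of these proposals, with arrival time $t'$, call $\mathsf{State}(z,t')$ for every $z$ in its dependence set. Then apply Algorithm 1.
> 3. Return the background value at $x$ left by that refresh, and the accepted polymer covering $(x,t)$, if there is one.

A rejected refresh has a test, whose ball contains $x$. Hence the previous background value is available in step 3.

**Proposition 4.1.** *For suitable $a,M$ and all sufficiently small $\lambda$, we have $\mathsf{acc}\le1$, and Algorithm 2 terminates almost surely. Let $\zeta$ be the configuration it gives at time $0$.*

1. *For finite cutoffs, $\zeta$ has the law in part 1 of Proposition 3.3.*
2. *For $L=T=\infty$, the expected cost of $\mathsf{State}(x,0)$ is finite.*
3. *As $L,T\to\infty$, the law of $\zeta$ on any fixed finite set of sites converges in total variation to its law for $L=T=\infty$.*
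4. *Let $r_x^*$ be the largest type in the polymer containing $x$, or $0$ if there is none. Every moment of $r_x^*$ is bounded uniformly in $x,L,T$.*

## 5. Conclusion and future directions

Weakly coupled subcritical polynomial fields can be simulated exactly, in the continuum and in infinite volume, at almost linear cost. Neither singularity with respect to the Gaussian reference nor divergent counterterms prevent this.

The result is a complexity theorem. We have not estimated $\lambda_0$ or implemented the method, and the constants produced by the proof are very large. They deteriorate as $\theta\to0$ and as the model approaches criticality. Reducing them is necessary before the method can compete with lattice simulation. On the theoretical side, the natural next question is whether weak coupling can be replaced by the whole high-temperature phase.

## 6. Proofs

### 6.1. Proofs of the results in section 3

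**Proof of Lemma 3.1.** We use induction on increasing $n$ and, for fixed $n$, on decreasing $m$. The right side of (3.3) involves only earlier symbols. Their arguments lie in $\Omega_t$, because $c_j$ is supported in $|k|\le2^{j+1}$. Reality and evenness are preserved.

Uniformly in $L\ge1$,
$$
|\nabla^\ell c_j|\le C2^{(2\kappa-d-\ell)j},\qquad L^{-d}\sum_{k'}c_j(k')\le C2^{2\kappa j}.
$$
The bound on $w$ now follows from the identities
$$
\sigma_{n,m+2}+2\kappa=\sigma_{n,m}=\sigma_{n_1,m_1}+\sigma_{n_2,m_2}+2\kappa-d .
$$

Write $\sigma=\sigma_{n,m}$. If the pair is not relevant, then $\sigma<0$, and integration in (3.4) gives the bound on $v$.

If the pair is relevant, the first integral in (3.4) is $O(2^{\sigma t})$. This holds because $\sigma>0$, except for $(1,q)$, where $w=0$. For $n=1$ the symbols do not depend on $k$, so the second integral vanishes. For $n\ge2$, evenness gives $\nabla w_u(0)=0$, and hence
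$$
\big|\nabla^\ell\big(w_u(k)-w_u(0)\big)\big|\le C|k|^{2-\ell}2^{(\sigma-2)u}\qquad(\ell=0,1).
$$
For $\ell\ge2$ we use the bound on $w$ directly. By (3.1) these bounds are integrable over $u\ge t$, and their integrals are $O(2^{(\sigma-\ell)t})$ on $\Omega_t$.

Convergence as $L,T\to\infty$ follows in the same induction, from convergence of Riemann sums and dominated convergence in $u$.

For finite cutoffs, (3.4) shows that $V_T$ is the integral of a polynomial containing only relevant monomials. Let $\xi$ be Gaussian with covariance $(j+1-t)C_j+\sum_{j<i<T}C_i$ on the torus. The formal series $-\log\mathbb E\exp(-V_T(\phi+\xi))$ solves $\mathcal H=0$. Its nonconstant coefficients satisfy the same triangular system as the $V_t^{n,m}$, with the same values at $T$, so they coincide with them.

At $t=0$ and constant $\phi$, (3.4) is then exactly the normalisation (2.2). Hence $V_T=\int P_{L,T}$. ∎

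**Proof of Lemma 3.2.** For a periodic function $y$,
$$
\lambda^nV_t^{n,m}(\rho_tK_{t+2}y)=2^{dt}\int_{\mathbb T_L}y(x)\int\Psi(z)\prod_{i=2}^my(x+2^{-j}z_i)\,dz\,dx ,\tag{6.1}
$$
where $\Psi$ is the Fourier transform, in $k_2,\dots,k_m$, of
$$
\lambda^n\rho_t^m2^{-dt}\,v_t^{n,m}(2^jk)\prod_{i=1}^m\vartheta(2^{j-t-2}k_i).
$$
We have $\lambda^n\rho_t^m2^{(\sigma_{n,m}-d)t}=\varepsilon_t^{qn-m}$. By Lemma 3.1, the Schwartz seminorms of $\Psi$ and $\partial_t\Psi$ are therefore $O(\varepsilon_j^{qn-m})$. Since $qn-m\ge2$ unless $(n,m)=(1,q)$, the second term of (3.5) is $2^{dt}$ times the integral of local terms of order $2$ built from $\chi$.

By translation invariance, any of the $m$ points in (6.1) can serve as the base point. Differentiation in $\phi$ thus gives the first formula in (3.7). For the second formula we treat the three parts of $\mathcal H$ separately.

- The time derivative gives $g$. It also gives terms in which a kernel or the prefactor is differentiated, or one factor $\chi$ becomes a multiple of $u\chi'$.
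- The second derivative replaces $f$ by $f''$, one factor $\chi$ by $\chi''$, or two factors by $\chi'$. It multiplies the kernel by $\rho_t^{-2}$ times the periodised covariance between the points concerned. In the variables $z$, this multiplier and all its derivatives are $O(\varepsilon_j^2)$.
- The quadratic part joins two copies of $f'+G_t$ by the kernel $2^{d(t-j)}\rho_t^{-2}C_j(2^{-j}z)$, whose Schwartz seminorms are $O(\varepsilon_j^2)$.

Apart from $g$, all of these are local terms of order $2$. Their sum is $\Pi_t$.

Now repeat the calculation with $f(u)=u^q$ and $\chi(u)=u$. The result is $2^{dt}\int\Pi_t^\circ$. On fields with frequencies in $|k|\le2^{j+2}$, this untruncated functional equals $V_t$ for all $t\in[j,j+1]$. So $\mathcal H[V]=2^{dt}\int\Pi^\circ_t$ on those fields.

On the other hand, (3.3) shows that, up to a constant,
$$
\mathcal H[V]=-\frac12\sum_{\substack{n_1,n_2\le N\\ n_1+n_2>N}}\ \sum_{m_1,m_2}\lambda^{n_1+n_2}\big\langle\nabla V^{n_1,m_1},C_j*\nabla V^{n_2,m_2}\big\rangle .
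$$
The symbols of these terms obey the bound for $w^{n,m}$, with $qn-m\ge2n-2\ge2N$. Representing them as in (6.1) defines $\Xi_t$ and proves the assertion about $\Pi_t^\circ-\Xi_t^\circ$.

Convergence of the kernels follows from Lemma 3.1 and the bounded pointwise convergence of the periodised covariances. ∎

We need two further lemmas for Proposition 3.3. The first is the key estimate of the paper.

**Lemma 6.1.** *Let the cutoffs be finite and $\lambda$ small. If $t\in(j,j+1)$ and $\phi$ has frequencies in $|k|\le2^{j+1}$, then*
$$
\int\mathfrak h_t(x;\phi)\,dx\ge-C2^{dj}\varepsilon_j^{2N}\|y\|_1 .
$$
*If $\phi$ has frequencies in $|k|\le2^T$, then $\int\mathfrak h^{\rm end}(x;\phi)\,dx\ge0$.*

**Proof.** Put $\tilde y=K_{j+1}\chi(y)$. This function has frequencies in $|k|\le2^{j+2}$, and satisfies $\|\tilde y\|_\infty\le C$ and $\|\tilde y\|_1\le C\|y\|_1$. Since $K_{j+1}y=y$,
$$
\|\chi(y)-\tilde y\|_1=\big\|(I-K_{j+1})(\chi(y)-y)\big\|_1\le C\|\chi(y)-y\|_1 .\tag{6.2}
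$$
By Lemma 3.2 we may replace $y$ by $\tilde y$ in $\int(\Pi_t^\circ-\Xi_t^\circ)$. Therefore
$$
2^{-dt}\int\mathfrak h_t=\int g(y)+\int\big[\Pi_t(x;y)-\Pi_t^\circ(x;\tilde y)\big]+\int\Xi_t^\circ(x;\tilde y).\tag{6.3}
$$
The last integral is $O(\varepsilon_j^{2N}\|y\|_1)$.

All factors $p(y)$ and $p^\circ(\tilde y)$ in the middle integral are bounded. Replacing them one at a time and using (6.2), we bound its absolute value by
$$
C\varepsilon_j^2\Big(\sum_p\|p(y)-p^\circ(\chi(y))\|_1+\|\chi(y)-y\|_1\Big).
$$
For each $p$ and every $u\in\mathbb R$,
$$
|p(u)-p^\circ(\chi(u))|+|\chi(u)-u|\le C\big(g(u)+|\beta'(|u|)|+|\beta''(|u|)|\big).
$$
Indeed, the left side vanishes for $|u|\le1$. For $|u|\ge2$ it is at most $C|u|\le Cg(u)$, by (3.6). For $1<|u|<2$ we have $\chi(u)=u$ and $f(u)-u^q=-\beta(|u|)(u^q-|u|)$, which gives the bound.

It remains to control the derivatives of $\beta$. Put $v=|u|-1\in(0,1)$. Then $\beta$ is $e^{-1/v}$ times a function that is smooth and positive on $[0,1]$. Hence $|\beta'|+|\beta''|$ is bounded both by $C\beta v^{-4}$ and by $Cv^{8N}$. Using the first bound when $v^4\ge\varepsilon_j$ and the second otherwise, we get
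$$
\varepsilon_j^2\big(|\beta'|+|\beta''|\big)\le C\varepsilon_j\,g(u)+C\varepsilon_j^{2N}|u| .
$$
So (6.3) is at least $(1-C\varepsilon_j)\int g(y)-C\varepsilon_j^{2N}\|y\|_1$. This proves the first claim.

For the second claim, $u^q-f(u)$ is nonnegative, and is at least $u^q/2$ for $|u|\ge2$. The polynomial $2^{-dT}\tilde P(\rho_Tu)$ has degree less than $q$ and coefficients $O(\varepsilon_T^2)$. Comparing through $\chi(y)^m$ and arguing as in (6.2),
$$
\big\|y^m-(K_{T+2}\chi(y))^m\big\|_1\le C\int y^q1_{\{|y|>2\}}\qquad(m<q).
$$
The positive term dominates for small $\lambda$. ∎

**Lemma 6.2.** *Let $W>0$ satisfy $W(x)\le W(x')(1+|x-x'|)^A$ for all $x,x'\in\mathbb R^d$. Put $y_t=\phi_t/\rho_t$. For $t\in[j,j+1]$,*
$$
\big\|W\,(y_t(\zeta)-y_t(\zeta'))\big\|_\infty\le C\varepsilon_j^{1/2}\sup_{x\in\mathbb Z^d}W(x)\|\zeta_x-\zeta'_x\| .
$$
*Also $y_t(0)=0$, and on the torus $\|y_t(\zeta)\|_1\le C\sum_x\|\zeta_x\|$.*

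**Proof.** By (3.2), equation (3.9) can be written
$$
\phi_{j+u^2}=\phi_j+u\,\xi_j-u\int_0^uC_j*\nabla U_{j+v^2}(\phi_{j+v^2})\,dv .
$$
The drift vanishes at $0$, because $U_t$ is even. By (3.7), its Lipschitz constant is at most
$$
C2^{(2\kappa-d)j}\,2^{dj}\rho_j^{-2}=C\varepsilon_j^2,
$$
both in the weighted supremum norm and in $L^1$. Since $\sum_j\varepsilon_j^2\le C$, Gronwall's inequality gives, in either norm,
$$
\|\phi_t-\phi'_t\|\le C\sum_{i\le j}\|\xi_i-\xi_i'\| .
$$
By (3.2), the $i$th term is at most $C\rho_i\varepsilon_i^{1/2}$ times the corresponding norm of $x\mapsto\|\zeta_x-\zeta'_x\|$. The numbers $\rho_i\varepsilon_i^{1/2}=2^{\kappa i}\varepsilon_i^{-1/2}$ increase geometrically, and the claims follow. ∎

Together with (3.8), this lemma shows that the integral defining $h_x$ converges when $T=\infty$.

**Proof of Proposition 3.3.**

*Part 1.* Fix $j$ and $\phi_j$. On the torus, $\mathcal AX=\sum_bX_be_j(\cdot-b)$ is a linear map on a finite-dimensional space, and $\mathcal A\mathcal A^*$ is convolution with $C_j$. Put
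$$
m_u(X)=\exp\Big(-U_{j+u^2}(\phi_j+u\mathcal AX)-\tfrac12\sum_bX_b^2\Big),\qquad \mathbf v_u(X)=-\mathcal A^*\nabla U_{j+u^2}(\phi_j+u\mathcal AX).
$$
Equation (3.9) is the flow of $\mathbf v_u$, which consists of diffeomorphisms. Direct differentiation gives
$$
\begin{aligned}
\partial_u\log m_u&=-2u\,\partial_tU-\langle\nabla U,\mathcal AX\rangle,\\
\operatorname{div}\mathbf v_u&=-u\,\mathbb E\,D^2U[\xi_j,\xi_j],\\
\mathbf v_u\cdot\nabla_X\log m_u&=u\langle\nabla U,C_j*\nabla U\rangle+\langle\nabla U,\mathcal AX\rangle .
\end{aligned}
$$
Their sum is $-2u\,\mathcal H[U]$. By Liouville's formula and a change of variables, every measurable $F\ge0$ satisfies
$$
\mathbb E\big[(Fe^{-U_{j+1}})(\phi_j+\xi_j)\big]=e^{-U_j(\phi_j)}\,\mathbb E\Big[F(\phi_{j+1})\exp\Big(-\int_j^{j+1}\mathcal H[U]_t(\phi_t)\,dt\Big)\Big],
$$
where the expectations are over standard normal $(\zeta_{j,b})_b$.

Apply this successively for $j=T-1,\dots,0$, starting from the function $Fe^{-(V_T-U_T)}$. We obtain
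$$
\int Fe^{-V_T}\,d\mu_{L,T}=\text{const}\cdot\mathbb E\big[F(\phi_T)\,e^{-\mathcal E}\big],
$$
with a positive constant independent of $F$. This is part 1.

*Part 2.* Combine Lemmas 6.1 and 6.2 with $\sum_j2^{dj}\varepsilon_j^{2N}\le C$.

*Part 3.* The two configurations in $D_{x,R}$ have $\|\zeta_z\|\le R^d$ everywhere, and differ only at distance $R-1$ from $x$. Let $I_j$ be the contribution to $D_{x,R}$ of $t\in[j,j+1]$. For finite $T$, let $I_T$ be the contribution of $\mathfrak h^{\rm end}$.

Apply Lemma 6.2 first with $W=1$ and then with $W=(1+\operatorname{dist}(\cdot,x))^{-A}$. The two rescaled fields satisfy
$$
\|y_t\|_\infty,\ \|y_t'\|_\infty\le C\varepsilon_j^{1/2}R^d,\qquad |y_t-y_t'|\le CR^{d-A}\big(1+\operatorname{dist}(\cdot,x)\big)^A .
$$
The densities are built from Schwartz kernels and from functions whose derivatives have a fixed polynomial growth. Since $A$ is arbitrary, it follows that
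$$
|I_j|\le C2^{dj}R^{-8dN}.
$$
If $R>\varepsilon_j^{-1/(4d)}$, this gives
$$
|I_j|\le C2^{dj}\varepsilon_j^NR^{-4dN}.\tag{6.4}
$$
If $R\le\varepsilon_j^{-1/(4d)}$, both rescaled fields are bounded by $C\varepsilon_j^{1/4}\le1$. Then (3.8), or the vanishing of $\mathfrak h^{\rm end}$, gives $|I_j|\le C2^{dj}\varepsilon_j^{2N}$. This again implies (6.4). Sum over $j$, using $N\eta\ge2d$ and $N\ge2$.

*Part 4.* The periodised fields $\xi_j$ converge boundedly and locally uniformly. By Lemma 3.2 the drifts converge uniformly, as functions of the field and the position. Gronwall's inequality with weight $(1+|x|)^{-1}$ gives convergence of $\phi_t$, and hence of $\mathfrak h_t$.

For large $j$, Lemma 6.2 gives $\|y_t\|_\infty\le1$ uniformly in the cutoffs. Thus (3.8) permits dominated convergence in $t$, and $\mathfrak h^{\rm end}$ vanishes for large $T$. ∎

### 6.2. Proofs of the results in section 4

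We first fix the constants. Put $\bar b=\sum_R\pi_R(2R-1)^d$, which is finite. At most $(2de)^k$ connected sets of size $k$ contain a given site. We can therefore choose $a$ and $M$ so that, on $\mathbb Z^d$ and on every torus,
$$
4a\bar b+\sum_{S\ni0}e^{-M|S|}\,|S|\,(2d+1+4a\bar b)\le\tfrac12 .\tag{6.5}
$$
The connected sets of size $k$ through a site can be listed in time $C^k$. We also take $M$ large enough that this cost is summable against the birth rates.

**Lemma 6.3.** *For small $\lambda$ we have $\mathsf{acc}\le1$. On the torus,*
$$
\mathcal E(\zeta)=J(\zeta)+\sum_S\mathcal E_S(\zeta|_S),\tag{6.6}
$$
*where $S$ runs over the connected components of $\bigcup_zB(z,2r(\zeta_z))$.*

**Proof.** By telescoping, $\mathcal E=\sum_{x,R}D_{x,R}$. Take $\lambda$ so small that the bound in part 3 of Proposition 3.3 is at most $a_R$ for every $R$. This is possible by (4.1).

If $D_{x,R}\ne J_{x,R}$, then some $z\in B(x,R)$ has $r(\zeta_z)\ge R$. Hence $B(x,R)\subset B(z,2r(\zeta_z))$, so this ball lies in exactly one component. This proves (6.6).

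Now apply (6.6) to a single polymer, extended by zero. Terms of $J$ whose balls miss $S$ vanish, so $|J|\le a|S|$. Part 2 of Proposition 3.3 gives
$$
\mathcal E_S(\tau)\ge-a|S|-C\sum_{z\in S}(r(\tau_z)+1)^d\ge-Cv,\qquad v:=\sum_{z\in S}r(\tau_z)^d,
$$
because $|S|\le4^dv$. Part 4 of that proposition extends the bound to $L=T=\infty$.

For $u\ge1$ and small $\varepsilon_0$, a union bound gives
$$
\gamma(\|\zeta_x\|>u)\le\sum_j2^{(j+2)d+1}e^{-u^2/(2\varepsilon_j)}\le e^{-u^2/(4\varepsilon_0)} .
$$
Thus $\mathsf p_0\ge1/2$ and $\mathsf p_r\le\exp(-r^d/(4\varepsilon_0))$ for $r\ge1$. Substituting in (4.2), we get $\mathsf{acc}\le\exp(Cv-v/(4\varepsilon_0))$, which is at most $1$ for small $\lambda$. ∎

**Proof of Proposition 4.1.**

*Termination.* We use the Mecke formula [18]. For a Poisson process $\mathcal N$ of intensity $\mathfrak m$ and a measurable function $H\ge0$, it states that
$$
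\mathbb E\sum_{e\in\mathcal N}H(e,\mathcal N)=\int\mathbb E\,H(e,\mathcal N\cup\{e\})\,\mathfrak m(de).
$$
The expected number of calls made directly by $\mathsf{State}(x,t)$ is at most the left side of (6.5).

Whether a proposal arriving at $t'$ is selected in step 1 depends only on its own marks and on proposals after $t'$. The calls it generates use only proposals before $t'$. These parts of the process are independent. By the Mecke formula and induction, the expected number of calls at depth $k$ is at most $2^{-k}$. So the recursion is finite almost surely.

*Part 1.* On the torus the proposals drive a Markov jump process. Consider the finite measure on states
$$
e^{-J(\zeta)}\prod_x\gamma_0(d\omega_x)\prod_{(S,\tau)}\Big[\mathsf p_0^{-|S|}e^{-\mathcal E_S(\tau)}\gamma^{\otimes S}(d\tau)\Big].\tag{6.7}
$$
A configuration determines its polymers, and the background values underneath them integrate to $1$. By (6.6), the image of (6.7) under the map to configurations is $\mathsf p_0^{-L^d}e^{-\mathcal E}\prod_x\gamma(d\zeta_x)$.

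We check detailed balance. A site $z$ in the support carries tests $(x,R)$ with intensity $4a_R1_{\{z\in B(x,R)\}}$. By Poisson thinning and (4.1), a refresh passes all its tests with probability
$$
\exp\big(-2a-\tfrac12[J(\zeta')-J(\zeta)]\big).
$$
Multiplying by $e^{-J(\zeta)}$ gives an expression symmetric in $\zeta$ and $\zeta'$, as required.

A birth passes its tests with probability $\exp(-2a|S|-[J(\zeta')-J(\zeta)])$. By (4.2), a compatible polymer is therefore added at rate
$$
\mathsf p_0^{-|S|}e^{-\mathcal E_S(\tau)}\,e^{-[J(\zeta')-J(\zeta)]}\,\gamma^{\otimes S}(d\tau).
$$
It is removed at rate $1$. Hence (6.7) is reversible.

Start the process from (6.7), normalised, at time $-t$, giving the initial polymers independent exponential lifetimes. As $t\to\infty$, with probability tending to $1$, all calls generated from time $0$ occur after $-t$ and after all initial polymers have died. On that event Algorithm 2 returns the state of this stationary process at time $0$. This proves part 1.

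*Part 4.* For every $k\ge1$,
$$
\mathbb E(r_x^*)^k\le\sum_{S\ni x}e^{-M|S|}|S|\sum_{r\ge0}2^{-r-1}r^k\le C .\tag{6.8}
$$
This bound holds even for the largest type among all proposals covering a given point.

*Part 2.* There are three costs: decisions, random marks and storage.

Suppose that a threshold can be computed to accuracy $\delta$ at cost $B\delta^{-1/2}$. Its comparison with an independent uniform variable is undecided at accuracy $2^{-k}$ with probability at most $4\cdot2^{-k}$. So the comparison has expected cost $O(B)$.

For a test $(x,R)$, Proposition 3.4 and (4.1) give $B\le CZ^CR^{4d}$, where $Z$ bounds the norms of the old and proposed values in the ball. The old values have type $0$ or come from earlier proposals. By (6.8), each moment of their maximum is $O(R^d)$. This leads to the sum $\sum_R\pi_RR^{5d}$, which is finite.

For $\mathsf{acc}(S,\tau)$, the constant $B$ is polynomial in $|S|$ and the proposed types. Indeed, $\mathcal E_S$ has at most $|S|^2$ terms. Each $\mathsf p_r$ is an explicit product over $j$, or a difference of two such products, and these converge doubly exponentially. Also $\mathsf p_r\ge\exp(-C(r+1)^{2d})$, so the required relative accuracy is obtained within the same cost.

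The sizes and types of proposals have exponential tails. The Mecke argument above now bounds the expected decision cost at depth $k$ by $C2^{-k}$.

Values with law $\gamma_r$ are generated one coordinate at a time, when needed. For $r=0$ the coordinates are independent truncated normals. For $r\ge1$, order the coordinates by level and first draw the earliest one that exceeds $r^d\varepsilon_j^{-1/2}$ in absolute value. The unnormalised probabilities of this index are explicit. Relative to the first index they decay faster than geometrically in $j$, uniformly in $r$. Rejection sampling, with a geometric level and a uniform position, thus has bounded expected cost. Given this index, the coordinates are independent normals restricted to explicit sets.

Finally, the Poisson process is generated on demand in cells, each consisting of a site and a unit time interval. On first visiting a cell, we generate the refreshes in it and the births that cover one of its points. We discard those meeting an already visited cell, and register the others in all cells they meet. Given the past, this has bounded expected cost.

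Given a chain of $k$ proposals leading to a call, the Mecke formula bounds the expected number of cells and registered proposals scanned by that call by $C(1+k)$. Since $\sum_k(1+k)2^{-k}<\infty$, part 2 follows.

*Part 3.* Fix a finite set of cells. The law of the proposals meeting these cells on the torus converges in total variation to its law on $\mathbb Z^d$, because supports and test balls of diameter comparable to $L$ have vanishing total intensity.

The recursion on $\mathbb Z^d$ from finitely many sites stays in a fixed finite set of cells with probability arbitrarily close to $1$. It makes finitely many comparisons, and almost surely none is a tie. By part 4 of Proposition 3.3, each threshold converges when its input configuration is fixed. Induction over the arrival times shows that, under a coupling of the proposals, all decisions agree with probability tending to $1$. ∎

### 6.3. Proofs of the results in section 2

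**Proof of Theorem 2.4.** Let $\zeta$ be the configuration of Proposition 4.1. Let $S_x$ be the support of the polymer containing $x$, or the empty set if there is none.

If $|z-x|<2r(\zeta_z)$, then $z\in S_x$. Therefore
$$
\|\zeta_z\|\le(1+|z-x|)^d\quad(z\notin S_x),\qquad \|\zeta_z\|\le(1+r_x^*+|z-x|)^d\quad(\text{all }z).\tag{6.9}
$$
In particular $\phi_t(\zeta)$ is defined, and Lemma 6.2 gives
$$
|\phi_t(x)|\le C\rho_t(1+r_0^*)^d(1+|x|)^d .
$$
For $i\ge1$, the increment $\phi_{i+1}-\phi_i$ has frequencies in $2^{i-1}\le|k|\le2^{i+1}$. Hence there is a Schwartz seminorm $\|\cdot\|_*$ such that, uniformly in the cutoffs,
$$
|\langle\phi_{i+1}-\phi_i,\psi\rangle|\le C2^{-i}(1+r_0^*)^d\|\psi\|_* .\tag{6.10}
$$
For $L=T=\infty$, it follows that $\phi=\lim_i\phi_i(\zeta)$ exists in $\mathcal S'(\mathbb R^d)$ and that $K_j\phi=K_j\phi_{j+2}$. Let $\nu$ be the law of $\phi$.

*Part 1.* For finite cutoffs, $\phi_T(\zeta)$ has law $\nu_{L,T}$, by Propositions 3.3 and 4.1. By (6.10), replacing $\phi_T$ by $\phi_j$ changes its pairing with $\psi$ by $O(2^{-j})$ in mean.

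Next replace $\zeta$ by $\zeta^{B(0,R)}$. For fixed $j$, this changes the pairing by $O(1/R)$ in mean, by (6.9) and Lemma 6.2 with weight $(1+|x|)^{-d-1}$. Both bounds are uniform in the cutoffs, including $L=T=\infty$.

For fixed $j$ and $R$, the remaining pairing converges in law, by part 3 of Proposition 4.1 and part 4 of Proposition 3.3. Letting $R$ and then $j$ tend to infinity proves convergence for each $\psi$. The Cramér–Wold device gives joint convergence.

*Part 2.* For each $x\in\Lambda$, call $\mathsf{State}(z,0)$ for all $z\in B(x,R)$, where
$$
R=\big\lceil C(2^j/\delta)^{\theta'}\big\rceil
$$
and $\theta'>0$ is chosen below. This gives access to $\zeta'=\zeta^{B(x,R)\cup S_x}$.

By the first bound in (6.9) and Lemma 6.2, for every $A>d$,
$$
\sup_{Q_x}\big|K_j\phi_{j+2}(\zeta)-K_j\phi_{j+2}(\zeta')\big|\le C\rho_jR^{d-A}.
$$
This bound is deterministic. It is at most $\delta/2$ if $A$ and the constant in $R$ are large enough.

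Now apply Proposition 3.4 to $\zeta'$, with accuracy $\delta/2$, exponent $\theta/2$ and $Z=(1+r_x^*+R)^d$. By parts 2 and 4 of Proposition 4.1, the expected cost for the cube $Q_x$ is at most
$$
CR^d+C\,\mathbb E(1+r_x^*+R)^{C_1}\,2^{dj}(2^j/\delta)^{\theta/2}.
$$
Here $C_1$ depends on $\theta$ but not on $\theta'$. Take $\theta'\le\theta/(2(C_1+d))$ and sum over $x\in\Lambda$ to obtain (2.3). All requests read the same Poisson process, so they refer to the same $\phi$. ∎

**Proof of Theorem 2.5.** Run independent copies of the sampler, and accept the first for which an independent uniform variable is smaller than the likelihood. The likelihood can be computed to accuracy $\delta$ at expected cost $O(\delta^{-1/2})$. As in section 6.2, each comparison therefore has finite expected cost.

The acceptance probability $\mathbb E_\nu\mathcal L$ is positive, and the accepted field has law $\nu^{\mathcal L}$. Conditioning on acceptance increases the expectation of a nonnegative variable by a factor of at most $1/\mathbb E_\nu\mathcal L$. Hence (2.3) and the moment bounds for $r_0^*$ remain valid.

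For a Schwartz function $\psi$, consider
$$
2^{-(j+2)d}\sum_{x\in\mathbb L_j,\ |x|\le2^j}\psi(x)\,K_j\phi(x).\tag{6.11}
$$
This is the pairing of $\phi$ with a Schwartz function $\psi^{(j)}$. Without the restriction $|x|\le2^j$, the Fourier transform of that function would be
$$
\vartheta(2^{-j}k)\sum_{n\in\mathbb Z^d}\hat\psi(k+2^{j+2}n).
$$
The rapid decay of $\psi$ and $\hat\psi$ gives $\|\psi^{(j)}-\psi\|_*\le C2^{-Aj}$ for every $A$.

Fix $\theta\in(0,1)$ with $(2d+2)\theta<\alpha$. At stage $i\ge0$, evaluate (6.11) for $\psi_1,\dots,\psi_l$ with $j=\lceil\theta i\rceil$ and $\delta=2^{-i-1}$. Let $Y_i$ be the value of $F$ at the result. By (6.10) and the moment bounds for $r_0^*$,
$$
\big\|Y_i-F(\phi(\psi_1),\dots,\phi(\psi_l))\big\|_{L^2}\le C2^{-\alpha i}.
$$
By (2.3), the expected cost of $Y_i$ is at most $C2^{(2d+2)\theta i}$.

Draw an independent level $I$ with $\mathbb P(I=i)=(1-2^{-\alpha})2^{-\alpha i}$. With $Y_{-1}=0$, return the single-term estimator of [24],
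$$
\widehat F=\frac{Y_I-Y_{I-1}}{(1-2^{-\alpha})\,2^{-\alpha I}} .
$$
Its mean is an absolutely convergent telescoping sum, which equals the required expectation. Its second moment is at most $C\sum_i2^{-\alpha i}$. Its expected cost is at most $C\sum_i2^{((2d+2)\theta-\alpha)i}$. Both are finite. ∎

## 7. Appendix

### 7.1. Numerical evaluation of the transport map

We prove Proposition 3.4. Fix a top level $j_*$ and put $\Theta=2^{j_*+1}/\delta$. Call a quantity *cheap* if, for all $A,\theta>0$, it can be computed with error at most $(\Theta Z)^{-A}$ in at most $CZ^C\Theta^\theta$ operations. Here $C$ may depend on $A$ and $\theta$.

We use two closure properties.

- Cheap quantities bounded by a power of $\Theta Z$ remain cheap under a fixed number of products, under sums of $O(\log(\Theta Z))$ terms, and under composition with $f$, $\chi$ or their derivatives.
- An integral in a fixed dimension is cheap if its integrand is cheap and, after division by one fixed power of $\Theta Z$, has each Schwartz seminorm bounded by a constant times a power of $Z$.

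For the second property, truncate the domain at radius $CZ^C\Theta^{\theta'}$ and use a composite Gauss rule with the reciprocal mesh. First choose $\theta'$ small, and then choose the order of the rule large. The same argument applies to smooth integrals over a unit cube and to rapidly convergent lattice sums.

**Step 1: the kernels are cheap.** We show that the symbols are cheap for $t=O(\log(\Theta Z))$, following the induction in Lemma 3.1.

The integrals over $[t,\infty)$ in (3.4) have geometrically decaying integrands, so they can be cut at $t+O(\log(\Theta Z))$. On each interval between consecutive integers, the symbols are polynomials in $t$ of bounded degree, by (3.3) and induction. The time integrals are therefore given exactly by a fixed quadrature rule on each interval. The integral over $k'$ at level $i$, in the variable $2^{-i}k'$, satisfies the second closure property by Lemma 3.1. This completes the induction.

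The kernels in Lemma 3.2 are products of Fourier integrals of these symbols and of the $c_j$. Such an integral may be replaced by zero when its rescaled argument exceeds $C(\Theta Z)^{\theta'}$. For smaller arguments, the oscillation only requires a mesh finer by that factor. So all the kernels are cheap, and so are the functions $e_j$.

**Step 2: solving the flow.** Use the coordinates $Y_{j,b}=\varepsilon_jX_{j,b}$, which are bounded by $CZ$. By (3.2) and (3.9), $y_t$ is a bounded linear function of the coordinates of levels at most $j$, in the supremum norm. Its spatial derivatives in the variable $2^jx$ are all $O(Z)$.

By (3.7), the vector field for $Y_j$ is a smooth map on $[0,1]\times\ell^\infty$ with the following properties.

- It is bounded by $C\varepsilon_j^2$. It is Lipschitz with constant $C\varepsilon_j^2$, both in $Y_j$ and in the coordinates of earlier levels.
- On the region where the coordinates are $O(Z)$, each of its derivatives is bounded by a constant times a power of $Z$, uniformly in $j$.
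- Given the coordinates, each component is cheap. Its evaluation reads only coordinates within distance $CZ^C\Theta^\theta$.

Explicit Runge–Kutta methods of every order exist, for example by extrapolation of Euler's method, and their error bounds hold in Banach spaces. Use one of sufficiently high order, with $CZ^C\Theta^\theta$ steps per level.

A uniform error in the evaluations of the vector field changes the result by at most a constant times that error. Errors inherited from earlier levels are amplified by at most $\prod_j(1+C\varepsilon_j^2)\le C$. We can thus attain accuracy $(\Theta Z)^{-A}$, for any fixed $A$, at all levels up to $j_*$.

This defines the numerical solution on the whole lattice, but we compute only the entries that influence the output on $Q_x$. They lie within distance $C(j_*+1)Z^C\Theta^{2\theta}$ of $x$. Each unit cube contains $O(2^{dj_*})$ coordinates of levels up to $j_*$. After decreasing $\theta$, the total cost is at most
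$$
CZ^C\,2^{dj_*}\,\Theta^\theta .\tag{7.1}
$$

**Step 3: the outputs.** For part 1, take $j_*=j+1$. Given the coordinates, each of the $O(2^{dj})$ required values of $K_j\phi_{j+2}$ is cheap. So (7.1) proves the claim.

For part 2, choose $j_*$ minimal such that $C\varepsilon_{j_*}^{1/2}Z\le1$ and $C2^{-3dj_*}\le\delta/2$. By Lemma 6.2, (3.8) and $N\eta\ge2d$, the levels above $j_*$ contribute at most $\delta/2$ to $h_x$. Moreover,
$$
2^{dj_*}\le CZ^C\delta^{-1/3}.
$$
At each remaining level $j$, append to the differential equation one component with derivative
$$
2u\int_{Q_x}\mathfrak h_{j+u^2}(x';\phi_{j+u^2})\,dx' .
$$
This is a sum of $2^{dj}$ cheap integrals over cubes of side $2^{-j}$. It is smooth in $u$ and the coordinates, with derivatives bounded by $C2^{dj}Z^C$, and it does not feed back into the flow. Step 2 therefore applies with the same cost (7.1). For small $\theta$ this cost is at most $CZ^C\delta^{-1/2}$. ∎
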